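\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\KF}{K_{\cF}}
\newcommand{\tang}{\operatorname{tang}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\val}{\operatorname{val}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title[A linear Darboux--Jouanolou bound]{A linear bound in the Darboux--Jouanolou theorem}
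\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a foliation of degree $d$ on the complex projective plane without rational first integral has at most $\kappa d$ irreducible invariant algebraic curves, where $\kappa$ is an absolute constant. This replaces the quadratic bound of Darboux and Jouanolou by one of optimal order. We deduce linear bounds for the curves which carry algebraic limit cycles and for the invariant hypersurfaces of foliations on $\bP^n$.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial differential equation in the plane with sufficiently many algebraic solutions has only algebraic solutions. This principle goes back to Darboux. In this paper we determine how many solutions are needed, up to a constant factor.

So let $\cF$ be a holomorphic foliation with isolated singularities on the complex projective plane $\bP^2$. Its {\em degree} $d$ is the number of its tangencies with a general line. A curve is {\em invariant} if it is tangent to $\cF$. A {\em rational first integral} is a nonconstant rational function which is constant along the leaves. Our main result is the following:

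\begin{theorem}\label{th:main}
There is an absolute constant $\kappa$ such that any foliation of degree $d\ge 1$ on $\bP^2$ without rational first integral has at most $\kappa d$ irreducible invariant algebraic curves.
\end{theorem}

Nothing is assumed about the singularities of the foliation, nor about the degrees or the singularities of the curves. The order of growth cannot be improved:

\begin{example}
The vector field $(x^d-1)\partial_x+\sqrt2\,(y^d-1)\partial_y$ defines a foliation of degree $d$ with $2d+1$ invariant lines, including the line at infinity. It has no rational first integral, since the ratio of its eigenvalues at $(1,1)$ is irrational.
\end{example}

Darboux \cite{Da} showed that $d(d+1)/2+1$ irreducible invariant curves $f_i=0$ of a polynomial vector field of degree $d$ yield a first integral $\prod f_i^{c_i}$ with complex exponents. Jouanolou \cite{Jo} proved that one more curve yields a rational first integral. The number $d(d+1)/2$ is the dimension of the space of polynomials in which the cofactors of the curves lie. This count has been refined by using multiplicities of invariant curves \cite{CLP} or the Newton polygon of the vector field \cite{Ch}. As far as we know, the general bound has remained quadratic in $d$.

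Bounds which are linear in $d$ were obtained by Pereira \cite{Pe} for curves of bounded degree: the invariant curves of degree $\le n$ have total degree $O(n^4d)$. However, $n$ cannot be bounded in terms of $d$. Already for $d=2$ there are invariant curves of arbitrarily high degree in the absence of a rational first integral \cite{CL}.

A polynomial vector field of degree $n$ with coprime components defines a foliation of degree $\le n$, and a foliation of degree $0$ is a pencil of lines. We thus get:

\begin{corollary}\label{c:main}
Let $P,Q\in\bC[x,y]$ be coprime of degree $\le n$, where $n\ge1$. If $P\partial_x+Q\partial_y$ has more than $\kappa n$ irreducible invariant algebraic curves, then it has a rational first integral. \qed
\end{corollary}

The proof treats the invariant curves as if they were members of a pencil, and localises the problem at one of the base points, which may be arbitrarily singular. To $k$ invariant curves we attach a family of rank two bundles with a connection along $\cF$, depending on about $k$ parameters. We find a possibly infinitely near point, where $\cF$ has some multiplicity $l$, such that the discriminant of these bundles is at most $O(d^2/l)$. A good choice of the parameters allows us to lower the discriminant at this point by an amount of order $k^2/l$. If $k/d$ is large, the resulting bundle is so unstable that the connection must preserve its destabilising subbundle, and this is excluded when there is no first integral.

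The use of Bogomolov's instability theorem \cite{Bo} follows Reider's method \cite{Re}. The last step is a second fundamental form argument of Grauert--M\"ulich type; see \cite[Lemma 5.1]{Fa} for a version for partial connections. The constant $\kappa$ produced by the proof is effective but large, and we do not determine its best value.

In \S\ref{s:appl} we give applications to algebraic limit cycles and to foliations of codimension one on $\bP^n$.

\section{Singularities along the invariant curves}\label{s:sing}

Throughout the paper, $O(B)$ denotes a quantity bounded in modulus by an absolute constant times $B$, and $A\lesssim B$ means $A\le O(B)$.

We first recall some facts from \cite[Ch. 1--3]{Br}. A foliation $\cF$ on a smooth surface $S$ is locally defined by a vector field $v$, or by a $1$-form $\omega$, with isolated zeros. We write $N$ for its normal bundle, so that $\omega$ generates $N^*\subset\Omega^1_S$, and $\KF=K_S+N$ for its canonical bundle. On $\bP^2$ we have $N=(d+2)H$ and $\KF=(d-1)H$, where $H$ is the class of a line. Let $\nu(x)$ be the order and $\mu(x)$ the Milnor number of $v$ at a point $x$. For compact $S$, the total Milnor number is $\mu(S)=c_2(S)+\KF\cdot N$.

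Blow up a singular point $j$. The exceptional curve $E_j$ is either invariant, and we set $l_j=\nu(j)$, or it is not, and we set $l_j=\nu(j)+1\ge2$. In the second case $E_j$ is called {\em dicritical}. The new bundles $N$ and $\KF$ are the pull-backs of the old ones minus $l_jE_j$ and $(l_j-1)E_j$, respectively. For a smooth rational curve $E$ one has:
\begin{equation}\label{eq:index}
\begin{array}{lll}
\KF\cdot E=Z(E)-2, & N\cdot E=Z(E)+E^2 & \text{if $E$ is invariant,}\\
\KF\cdot E=\tang(E)-E^2, & N\cdot E=\tang(E)+2 & \text{otherwise.}
\end{array}
\end{equation}
Here $Z(E)$ is the number of zeros of $v_{|E}$, counted with multiplicities. The number of tangencies $\tang(E)\ge0$ is positive if $E$ contains a singular point.

A singular point is a {\em node} if $\cF$ is defined in suitable analytic coordinates by $qx\partial_x+py\partial_y$, where $p\ge q\ge1$ are coprime integers. At any other singular point with non-nilpotent linear part there are at most two invariant branches, and they are smooth and transversal.

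\medskip

Consider a finite sequence of blow-ups at singular points, all lying over the first centre $o$. We call {\em cluster} a connected component of the union of the invariant exceptional curves, and {\em corner} a point where two such curves meet. If $\Gamma$ is a cluster of $n$ curves, then:
\begin{equation}\label{eq:cs}
\sigma(\Gamma):=1+\sum_{E\subset\Gamma}\KF\cdot E=\sum_{E\subset\Gamma}Z(E)-2(n-1)-1\ \ge\ 0 .
\end{equation}
This is the argument of Camacho and Sad \cite{CS}. If \eqref{eq:cs} fails, then the only singular points on $\Gamma$ are the $n-1$ corners, and they are nondegenerate. The two Camacho--Sad indices at each corner are then inverse to each other. Since $\Gamma$ is a tree, there are numbers $t_E\ne0$ such that the index of $E$ at $E\cap E'$ is $-t_{E'}/t_E$. The indices along $E$ add up to $E^2$. Hence $\sum t_EE$ lies in the kernel of the intersection matrix of $\Gamma$, which is impossible.

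\begin{lemma}\label{l:count}
In the above situation:
\begin{enumerate}
\item there are at most $l_o$ dicritical curves $E$, and $\sum\KF\cdot E\le 3l_o$, the sum being taken over these curves;
\item the clusters contain at most $6l_o$ singular points other than corners.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta_j\le2$ be the number of exceptional curves through the centre $j$. Blowing up $j$ changes $\sum_E\KF\cdot E$, taken over all exceptional curves, by $(l_j-1)(1-\beta_j)$. Therefore:
\begin{equation}\label{eq:total}
\sum_E\KF\cdot E=l_o-1-\lambda,\qquad\text{where }\ \lambda:=\sum_{\beta_j=2}(l_j-1).
\end{equation}
Let $g$ be the number of clusters and $\delta$ the number of dicritical curves, and let $\sum'$ denote summation over the latter. For a dicritical $E_j$, let $u_j$ be the number of centres on it with $\beta=1$. In the final dual graph, $E_j$ has $\beta_j+u_j$ neighbours, and $\KF\cdot E_j\ge-E_j^2\ge1+u_j$. Contracting each cluster to a vertex gives a tree, so $g+\delta-1\le\sum'(\beta_j+u_j)$. The left hand side of \eqref{eq:total} equals $\sum'\KF\cdot E_j+\sum\sigma(\Gamma)-g$. We get:
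\begin{equation}\label{eq:slack}
{\sum}'(2-\beta_j)+\sum\sigma(\Gamma)+\lambda\le l_o .
\end{equation}

Each dicritical curve contributes at least $1$ to the first sum or to $\lambda$. Let $i$ be a centre counted in some $u_j$. If no dicritical curve lies over $i$, then the fibre over $i$ is a cluster $\Gamma$. Applying \eqref{eq:total} at $i$, we see that $\sigma(\Gamma)$ and the centres over $i$ contribute together at least $l_i\ge1$ to \eqref{eq:slack}. All these contributions are distinct, so there are at most $l_o-\delta$ such centres $i$. Any other $i$ is determined by a first dicritical curve lying over it, so there are at most $\delta$ of those.

Thus $\delta\le l_o$ and $\sum'u_j\le l_o$, whence $g\le2l_o+1$. Now \eqref{eq:total} gives $\sum'\KF\cdot E_j+\sum\sigma(\Gamma)\le3l_o$, which proves (a). A cluster $\Gamma$ contains at most $\sigma(\Gamma)+1$ singular points other than corners, and (b) follows.
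\end{proof}

Let $E_j^*$ be the total transform of $E_j$, and let $\mult(E)$ be the coefficient of $E$ in $E_o^*$. The next proof rests on a form of the multiplicity formula of \cite{CLS} and \cite{He}.

\begin{lemma}\label{l:mult}
If $\nu(j)\ge2$, then $\mult(E_j)\le2(l_o+1)$.
\end{lemma}

\begin{proof}
We may assume that the only centres are $j$ and the points below it. Let $I$ be the sum of the invariant exceptional curves and $\val(E)$ the number of invariant neighbours of $E$. Then:
\[ l_o+1\ \ge\ (N-I)\cdot E_o^*=\sum_E\mult(E)\,(N-I)\cdot E .\]
For invariant $E$ we have $(N-I)\cdot E=Z(E)-\val(E)\ge0$. By \eqref{eq:cs}, this is positive for some $E$ in each cluster. For dicritical $E$ we have $(N-I)\cdot E=2+\tang(E)-\val(E)$. This is negative, and then equal to $-1$, only if $E$ has three invariant neighbours. One of them then belongs to a cluster $\Gamma_E$ lying over a point of $E$, all of whose curves have multiplicity $\ge\mult(E)$. The clusters $\Gamma_E$ are distinct. After grouping each such $E$ with $\Gamma_E$, all terms of the sum become nonnegative.

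Since $\nu(j)\ge2$, we have $(N-I)\cdot E_j\ge3-\val(E_j)\ge1$. If $E_j$ belongs to no $\Gamma_E$, we are done. If $E_j\subset\Gamma_E$, then this group contributes at least $(3-\val(E_j))\mult(E_j)-\mult(E)$. When $\val(E_j)=2$ we have $\mult(E_j)\ge2\mult(E)$. So the contribution is at least $\mult(E_j)/2$ in all cases.
\end{proof}

From now on $\cF$ is a foliation of degree $d\ge1$ on $\bP^2$.

\begin{definition}\label{d:S}({\bf The surface $S$})\\
First blow up singular points with nilpotent (possibly zero) linear part, until none is left. Then blow up singular points lying on dicritical curves, until none is left. We denote by $S$ the resulting surface and by $I$ the sum of its invariant exceptional curves. We set:
\[ \mu':=d^2+d+1-\sum_{l_j\ge2}(l_j^2-l_j-1),\qquad \Lambda:=\mu'+\sum_{l_j\ge2}l_j ,\]
where $j$ runs over the centres.
\end{definition}

The first stage ends by Seidenberg's theorem \cite{Se}. The second stage creates no nilpotent points, and each of its steps lowers $\tang(E_j)$ for some dicritical curve $E_j$. Initially $\tang(E_j)=l_j-2$, and this is zero for the dicritical curves created in the second stage. So the second stage has at most $\sum_{l_j\ge2}(l_j-2)$ steps.

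\begin{proposition}\label{p:S}\
\begin{enumerate}
\item $\mu'\ge0$, \ $l_j\le d+1$, \ $\sum_{l_j\ge2}l_j^2\lesssim d^2$ \ and \ $d\lesssim\Lambda\lesssim d^2$.
\item The number of centres and the numbers $\mu(S)$, $-N^2$, $-(N-I)^2$ are $\lesssim\Lambda$.
\item The coefficients of every $E_j^*$ are $\lesssim d^3$.
\item Over a centre $o$ there are at most $l_o$ nodes, and at most $7l_o$ singular points which lie on non-exceptional invariant curves.
\end{enumerate}
\end{proposition}

\begin{proof}
(a). Let $n_1$ be the number of centres with $l_j=1$. Each blow-up changes the total Milnor number by $1+l_j-l_j^2$, so $\mu(S)=\mu'+n_1$. By \eqref{eq:cs}, a cluster of $n$ curves carries total Milnor number at least $n$. Hence $\mu(S)\ge n_1$ and $\mu'\ge0$. The upper bounds follow, and the lower bound comes from $d^2\le\mu'+\sum_{l_j\ge2}l_j^2\le(d+1)\Lambda$.

(b) and (c). Suppose that $v$ has linear part $y\partial_x$, and let $\alpha$ be the coefficient of $x^2$ in $v(y)$. The blow-up $y=xt$ has a single singular point, with linear part $\alpha x\partial_t$. Since $v(x)$ is now divisible by $x$, it has no term in $t^2$. So, if $\alpha\neq0$, the next blow-up has a single singular point, with zero linear part. Thus every centre of the first stage with $\nu=1$ is followed, after at most two steps, by a centre with $\nu\ge2$.

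This bounds the number of centres, hence also $\mu(S)$. Next we have $-N^2=\sum l_j^2-(d+2)^2\le n_1+\sum_{l_j\ge2}(l_j+1)$ and
\[ -(N-I)^2=-N^2+2(N-I)\cdot I+I^2\le-N^2+2\sum_{E\subset I}Z(E)\le-N^2+4\mu(S).\]
By Lemma \ref{l:mult}, the curves of the first stage have multiplicity $\lesssim d$. Each of the $O(d^2)$ centres of the second stage lies on one of them, so it increases the largest multiplicity by $O(d)$.

(d). Resolving a node creates a dicritical curve. A corner which is not a node lies on no third invariant curve. So (d) follows from Lemma \ref{l:count}.
\end{proof}

At each node $z$ of $S$ we choose linearising coordinates in which the exceptional curves through $z$ are axes. We give $x$ and $y$ the weights $q$ and $p$, and we set $b_z=p/q\ge1$. The invariant branches at $z$ are the two axes and the curves $y^q=\alpha x^p$, $\alpha\ne0$. We call {\em principal} all of them except $\{x=0\}$. We say that $z$ is {\em free} if $\{y=0\}$ is not exceptional.

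For an invariant curve $C$, let $w_z(C)$ be the weight of its weighted homogeneous local equation. Set $w_z(N)=p+q$, extend $w_z$ by linearity, and put $m_z=w_z/\sqrt{pq}$. Then $m_z^2\ge b_z$ for a principal branch, $m_z^2=1/b_z$ for $\{x=0\}$, and $m_z(N)^2\le b_z+3$.

\begin{definition}
Given a set $\cN$ of nodes, and linear combinations $A$, $B$ of $N$ and of invariant curves, we set:
\[ A\circ B:=A\cdot B-\sum_{z\in\cN}m_z(A)\,m_z(B).\]
\end{definition}

Let $C\ne C'$ be irreducible invariant curves. Their intersection number at a node $z$ is $m_z(C)m_z(C')$, so $C\circ C'$ counts their intersections outside $\cN$. By adjunction, $(N-C)\cdot C$ is a sum of local indices. Each index is the sum of the orders of $v$ on the branches of $C$, minus twice the delta invariant of $C$. At a node, $v$ has order one on every branch, and $C$ has Milnor number $(w-p)(w-q)/pq$, where $w=w_z(C)$, see \cite{MO}. The index at a node is therefore:
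\begin{equation}\label{eq:gsv}
m_z(N-C)\,m_z(C)\le1 .
\end{equation}
The order of $v$ on a smooth invariant branch is at most $\mu(x)$. So, if a reduced invariant curve $\sum C_i$ has normal crossings outside $\cN$, then:
\begin{equation}\label{eq:nc}
(N-C_i)\circ C_i\ge0,\qquad\sum_i(N-C_i)\circ C_i\lesssim\Lambda,\qquad\sum_{i\ne i'}C_i\circ C_{i'}\lesssim\Lambda .
\end{equation}

In what follows, $C_i$ always denotes the strict transform on $S$ of an irreducible invariant plane curve, and $a_i$ denotes its degree. The numbers $b_z$ are not bounded in terms of $d$, and we shall need their exact coefficient in the next estimate.

\begin{proposition}\label{p:self}
Let $D=\sum C_i$ be reduced, of degree $>d+2$. If $G=D+I$ has normal crossings outside $\cN$, then:
\[ -\sum_iC_i\circ C_i\le\sum_{z\in\cN\ \mathrm{free}}b_z+O(\Lambda).\]
\end{proposition}

\begin{proof}
We claim that $(G-N)\circ(G-N)\le0$. Suppose not. The bundle $n(G-N)$ has at least $n^2(G-N)^2/2-o(n^2)$ sections. Asking for weighted order $\ge nw_z(G-N)$ at $z$ imposes at most $n^2m_z(G-N)^2/2+o(n^2)$ conditions. So the dimension of the space of sections satisfying this at all $z\in\cN$ grows like $n^2$.

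Such a section is a symmetric differential, locally of the form $g\,(\omega/f)^n$, where $f$ is an equation of $G$. It is logarithmic along $G$ outside $\cN$. At $z\in\cN$, the form $\omega/xy$ is a combination of $dx/x$ and $dy/y$. The monomials of $g\,(xy)^n$ are divisible by $(xy)^n$ and have weight $\ge nw_z(G)$, so they lie in the Newton polygon of $f^n$. Hence $g\,(xy/f)^n$ has no pole along any toric exceptional divisor.

Resolve the nodes of $\cN$ by toric blow-ups, and blow up the remaining double points of $G$. Our sections become logarithmic along the total transform of $G$. The saturation of $N^*$ in the sheaf of logarithmic $1$-forms is thus big. This contradicts the Bogomolov--Sommese theorem, by which an invertible subsheaf of that sheaf has Iitaka dimension $\le1$ \cite[Corollary 6.9]{EV}.

Since $N-G=(N-I)-D$, the claim reads:
\[ -D\circ D\le-(N-I)\circ(N-I)+2(N-G)\circ D .\]
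By \eqref{eq:nc}, the last term is $\lesssim\Lambda$ and $D\circ D=\sum C_i\circ C_i+O(\Lambda)$. Moreover $m_z(N-I)^2$ is at most $b_z+3$ if $z$ is free, and at most $1$ otherwise. We conclude by Proposition \ref{p:S}(b).
\end{proof}

The following statement will provide the point at which we localise. For a nonempty set $\cA$ of curves $C_i$, consider the class:
\[ \varphi=\varphi_\cA:=\frac1{|\cA|}\sum_{i\in\cA}\frac{C_i}{a_i}=H-\sum_j\varphi_jE_j^*,\qquad\varphi_j\ge0 .\]

\begin{proposition}\label{p:point}
There is an absolute constant $\varepsilon>0$ with the following property. Let $\cH$ be a set of centres, and assume that each of the numbers
\begin{equation}\label{eq:small}
d\,N\cdot\varphi,\qquad\frac{d^2}{|\cA|^2}\sum_{i\in\cA}\frac{\max(0,-C_i^2)}{a_i^2},\qquad d\sum_{j\notin\cH}\varphi_j
\end{equation}
is at most $\varepsilon\Lambda$. Then there is $o\in\cH$ such that $\Lambda\lesssim d^2/l_o$ and $d\,\KF\cdot\varphi\lesssim d^2/l_o$.
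\end{proposition}

\begin{proof}
We always have $\Lambda\lesssim d^2$ and $\KF\cdot\varphi<d$, so we may assume that $l_j\ge2$ for all $j\in\cH$. Put $x_j=(d+2)\varphi_j$. The second hypothesis gives $-d^2\varphi^2\le\varepsilon\Lambda$. Therefore:
\[ \sum_j(l_j-x_j)^2=-\bigl(N-(d+2)\varphi\bigr)^2\le\sum_jl_j^2-(d+2)^2+O(\varepsilon\Lambda).\]
We remove the centres with $l_j=1$, by using $(1-x_j)^2\ge1-2x_j$ and the third hypothesis. By the definition of $\mu'$, we get:
\begin{equation}\label{eq:dev}
\mu'+\sum_{l_j\ge2}(l_j-x_j)^2\le\sum_{l_j\ge2}(l_j+1)+O(\varepsilon\Lambda).
\end{equation}
For $l\ge2$ and $x\ge0$ one has $(l-x)^2-l-1\ge l/10-16x$, as one checks separately for $x\le l/10$ and for $x>l/10$. Applying this to the centres outside $\cH$ gives $\Lambda\lesssim\sum_{j\in\cH}l_j+\varepsilon\Lambda$.

For small $\varepsilon$ it follows that $\cH\ne\emptyset$. If $o\in\cH$ has the least value of $l_j$, then $\Lambda\lesssim\sum_{j\in\cH}l_j^2/l_o\lesssim d^2/l_o$. Finally, $\KF\cdot\varphi=N\cdot\varphi-3+\sum\varphi_j$, and $x_j\le2l_j+(l_j-x_j)^2$. So \eqref{eq:dev} and the hypotheses give $d\,\KF\cdot\varphi\lesssim\Lambda$.
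\end{proof}

\section{Proof of the main result}\label{s:proof}

In this section we assume that $\cF$ has no rational first integral.

Let $D=\sum_{i\in\cB}C_i$ be reduced, and let $L$ be an effective divisor made of other curves $C_i$. We write $f_i$, $f_D$, $f_L$ for local equations. A section $\theta$ of $N^*(D-L)$ is a $1$-form with a logarithmic pole at the general points of $D$, so it has residues there. For $c\in\bC^\cB$ we define:
\[ \cE_c:=\{(g,\theta)\in\cO_S\oplus N^*(D-L)\mid\res_{C_i}\theta=c_i\,g_{|C_i}\text{ for all }i\in\cB\}.\]
This sheaf is reflexive, hence locally free of rank two. The projection to $g$ gives an exact sequence:
\begin{equation}\label{eq:ext}
0\to N^*(-L)\to\cE_c\to\cI\to0,
\end{equation}
where $\cI$ is an ideal sheaf. The Lie derivative defines a connection along $\cF$, namely $\nabla_v(g,\theta)=(v(g),\mathrm{Lie}_v\theta)$; on the second factor this is Bott's connection. It preserves $\cE_c$, because $D$ and $L$ are invariant and $\res(\mathrm{Lie}_v\theta)=v(\res\theta)$.

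At a node $z$, all these data are weighted homogeneous. So $\cE_c$ has a local basis $(g_1,\theta_1)$, $(g_2,\theta_2)$ which is homogeneous, of some weights $s_1$, $s_2$. Since $g_1\theta_2-g_2\theta_1$ generates $N^*(-L)$, we have:
\[ s_1+s_2=n_z:=w_z(N+L).\]
We call $\gamma_z:=|s_1-s_2|$ the {\em gap} of $\cE_c$ at $z$. Similarly, the {\em gap} on a dicritical curve $E$ is the difference of the degrees of the two summands of $\cE_{c|E}$.

\begin{lemma}\label{l:length}\
\begin{enumerate}
\item The colength of $\cI$ at a point $x$ is at most $\mu(x)+(L\cdot D)_x$. In particular it is zero at the regular points of $\cF$.
\item The colength of $\cI$ at a node $z$ is $(n_z^2-\gamma_z^2)/4pq$.
\item If $L=2C$ with $C$ irreducible, then $\gamma_z^2/pq\ge b_z-6$ at every node $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a). Write $v=P\partial_x+Q\partial_y$ and $\eta=\sum c_i\,df_i/f_i$. The function $\eta(v)$ is holomorphic, and $P\eta-\eta(v)dx$ vanishes on $v$. So $f_L\cdot(P,P\eta-\eta(v)dx)$ is a section of $\cE_c$. Thus $\cI$ contains $f_LP$, and likewise $f_LQ$. It also contains $f_D$.

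(b). We have $\cI=(g_1,g_2)$, whose colength is $s_1s_2/pq$.

(c). One of $g_1,g_2$ is not divisible by $x$, so its weight $s$ is a multiple of $p$. Since $w_z(C)\equiv0$ or $q$ modulo $p$, we have $\pm\gamma_z=n_z-2s\equiv p+q$ or $p+3q$ modulo $2p$. Hence $\gamma_z\ge p-3q$, and (c) follows.
\end{proof}

Let $\Delta=4c_2-c_1^2$ denote the discriminant. Suppose that the coefficients of $L$ are at most $2$, and that the support of $D+L$ has normal crossings outside $\cN$. Then \eqref{eq:ext} and Lemma \ref{l:length} give:
\begin{equation}\label{eq:disc}
\Delta(\cE_c)\le O(\Lambda)-(N+L)\circ(N+L)-\sum_{z\in\cN}\frac{\gamma_z^2}{pq},
\end{equation}
where $p$ and $q$ depend of course on $z$. We now show that one may prescribe large gaps.

\begin{lemma}\label{l:gaps}
Let $W\subset\bC^\cB$ be a linear subspace. Choose numbers $0<t_z\le n_z$ for some nodes $z$, and integers $0<t_E\le L\cdot E$ for some dicritical curves $E$. If
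\[ \sum_z\Bigl(\frac{t_z}{pq}+7\Bigr)+\sum_Et_E<\dim W,\]
then there is a nonzero $c\in W$ such that $\cE_c$ has gap $\ge t_z$ at each $z$ and gap $\ge t_E$ on each $E$.
\end{lemma}

\begin{proof}
We express each requirement by equations which are bilinear in $c$ and in an auxiliary nonzero vector $g$. We call {\em excess} the number of equations minus the dimension of the projective space in which $g$ varies.

A dicritical curve $E$ contains no singular point. So \eqref{eq:ext} restricts to an extension of $\cO_E$ by $\cO_E(-n)$, where $n=(N+L)\cdot E\ge t_E+2$. Its class depends linearly on $c$. Put $s=\lfloor(n-t_E)/2\rfloor$. If a nonzero $g\in H^0(\cO_E(s))$ sends this class to zero in $H^1(\cO_E(s-n))$, then $\cO_E(-s)$ maps nontrivially to $\cE_{c|E}$, and the gap is at least $n-2s\ge t_E$. The excess is $(n-s-1)-s\le t_E$.

At a node $z$, let $s$ be the largest multiple of $q$ which is $\le(n_z-t_z)/2$. It suffices to find a section $(g,hf_L\omega/f_D)$ of $\cE_c$ of weight $s$ with $g\ne0$. Here $h$ is a polynomial of weight $s+w_z(D)-n_z$. Each branch of $D$ imposes at most one equation, and there are at most $w_z(D)/pq+2$ branches. As $h$ has weight less than $w_z(D)$, it is determined by the residues. The polynomials of weight $u$ form a space of dimension $\ge u/pq-1$. After eliminating $h$ we are therefore left with at most $(n_z-s)/pq+3$ bilinear equations in $(c,g)$. The excess is at most $(n_z-2s)/pq+5\le t_z/pq+7$.

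Altogether we have groups of $e_\alpha$ bilinear equations on $\bP(W)\times\bP^{k_\alpha}$, with $\sum\max(0,e_\alpha-k_\alpha)\le\dim\bP(W)$. The product of their classes in the cohomology of $\bP(W)\times\prod\bP^{k_\alpha}$ is then nonzero, so they have a common solution.
\end{proof}

A gap at a node lowers the discriminant by \eqref{eq:disc}. A gap on a dicritical curve has a similar effect, once we propagate it along the leaves.

\begin{lemma}\label{l:modif}
Let $B$ be a sum of pairwise disjoint dicritical curves $E$, on which $\cE_c$ has gaps $\ge t_E$. There is a locally free subsheaf $\cE'\subset\cE_c$, equal to $\cE_c$ outside $B$, such that $\nabla_v\cE'\subset\cE'(B)$ and
\[ \Delta(\cE')\le\Delta(\cE_c)-\sum_E\Bigl(\frac{t_E^2}{2\KF\cdot E}-t_E\Bigr).\]
If $B$ lies over a centre $o$ and $T=\sum t_E$, then $\Delta(\cE')\le\Delta(\cE_c)-T^2/6l_o+T$.
\end{lemma}

\begin{proof}
We may treat each $E=\{f=0\}$ separately. Put $t=t_E$ and $k=\KF\cdot E\ge-E^2>0$. Let $\mathcal Q$ be a summand of least degree of $\cE_{c|E}$. Let $\cE^a$ consist of the sections $s$ of $\cE_c$ such that $s,\nabla_vs,\dots,\nabla_v^{a-1}s$ project to zero in $\mathcal Q$. Then $\nabla^a$ induces an $\cO_S$-linear map $\cE^a\to\mathcal Q\otimes\KF^{\otimes a}$ with kernel $\cE^{a+1}$. It sends $f^as$ to the class of $a!\,v(f)^as$, so it is nonzero. Its image is a line bundle $\mathcal Q_a$ on $E$ of degree $\le\deg\mathcal Q+ak$. The formula for an elementary modification gives:
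\[ \Delta(\cE^{a+1})-\Delta(\cE^a)=4\deg\mathcal Q_a-2c_1(\cE^a)\cdot E-E^2\le-2t+(4a+1)k .\]
Take $\cE'=\cE^u$ with $u=\lfloor t/2k\rfloor$. The total change is at most $-2ut+2u^2k\le-ut\le-t^2/2k+t$. For $u\ge1$ we have $\nabla_v\cE^u\subset\cE^{u-1}\subset\cE^u(E)$. The last assertion follows from Lemma \ref{l:count}(a) and the Cauchy--Schwarz inequality.
\end{proof}

The dual graph of the exceptional divisor is a forest. So the dicritical curves split into two families, each consisting of pairwise disjoint curves.

The next proposition is the only place where we use the absence of a first integral.

\begin{proposition}\label{p:stable}
Let $1\le e<|\cB|$ be such that any $e$ curves of $\cB$ have total degree at least $(d+2+\deg L)/2$. There is a subspace $W\subset\bC^\cB$ of dimension $|\cB|-e$ with the following properties. Let $c\in W$ be nonzero and let $\cE'$ be as in Lemma \ref{l:modif}, possibly with $B=0$. Then:
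\begin{enumerate}
\item $-\Delta(\cE')\le d^2$.
\item Let $\cA$ and $o$ be as in Proposition \ref{p:point}, and let $B$ lie over $o$. Suppose that $|\cA|\ge2d$, or that all curves of $\cA$ have degree $\ge d$. Then $-\Delta(\cE')\lesssim d^2/l_o$.
\end{enumerate}
\end{proposition}

\begin{proof}
The closed rational sections of $N^*$ form a space of dimension $\le1$, since the quotient of two of them is constant along the leaves. Let $\theta_0$ span this space. Let $\rho_i\in\bC$ be its residue along $C_i$ if it has a simple pole there, and put $\rho_i=0$ otherwise. Take $W$ general of dimension $|\cB|-e$. It meets trivially the sum of $\bC\rho$ and of any coordinate subspace of dimension $e-1$. So a nonzero $c\in W$ differs from every multiple of $\rho$ in at least $e$ coordinates.

We may assume that $\Delta(\cE')<0$. By Bogomolov's theorem \cite{Bo}, there is a saturated invertible subsheaf $A\subset\cE'$ such that $\xi=2c_1(A)-c_1(\cE')$ satisfies $\xi^2\ge-\Delta(\cE')$ and is positive on ample classes. In particular:
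\[ 0<\xi\cdot H=2A\cdot H+d+2+\deg L .\]

We claim that $\nabla$ does not preserve $A$ at the generic point. Since $\xi\cdot H>0$, the sheaf $A$ is not contained in $N^*(-L)$. So it is generically spanned by a pair $(1,\theta)$. If it is preserved, then $\mathrm{Lie}_v\theta=0$, hence $\theta$ is closed and $\theta=\alpha\theta_0$. The first component of any section of $A$ must then vanish along each $C_i$ with $c_i\ne\alpha\rho_i$. There are at least $e$ such curves, which gives $\xi\cdot H\le0$. This proves the claim.

Thus $\nabla$ induces a nonzero $\cO_S$-linear map $A\to(\cE'/A)\otimes\KF(B)$. The class $\KF+B-\xi$ therefore contains an effective divisor $R$, and $h:=\xi\cdot H\le d-1$. The Hodge index theorem gives $\xi^2\le h^2$, whence (a).

For (b), note that $R$ has degree $<d$. The set $\cA'$ of the curves of $\cA$ not contained in $R$ has thus at least $|\cA|/2$ elements. Put $\varphi'=\varphi_{\cA'}$. We have $B\cdot C_i\le a_i$, and $\KF\cdot C_i\ge-2$ since $C_i$ is invariant. Therefore:
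\[ \xi\cdot\varphi'\le\KF\cdot\varphi'+1\le2\KF\cdot\varphi_\cA+3,\qquad-d^2\varphi'^2\le4\varepsilon\Lambda .\]
The class $\xi-h\varphi'$ is orthogonal to $H$, so its square is $\le0$. By Proposition \ref{p:point}, we get $\xi^2\le2h\,\xi\cdot\varphi'-h^2\varphi'^2\lesssim d^2/l_o$.
\end{proof}

We now put $r=Md$, where $M$ is a sufficiently large absolute constant, divisible by $800$. The implied constants below do not depend on $M$. We treat separately the curves of comparable degrees and the curves of very large degree.

\begin{proposition}\label{p:A}{\bf (comparable degrees)}\\
There is no set $\cA$ of $r$ invariant curves whose degrees differ pairwise by a factor of at most $r^{1/5}$.
\end{proposition}

\begin{proof}
Suppose that there is one. Let $\cN$ be the set of points where $\sum_{i\in\cA}C_i+I$ does not have normal crossings; these are nodes. We call {\em place} a centre or a point of $\cN$. For a place $j$, let $m_{ij}$ be the multiplicity of $C_i$ at $j$ if $j$ is a centre, and $m_j(C_i)$ if $j$ is a node. Then $C_i\circ C_{i'}=a_ia_{i'}-\sum_jm_{ij}m_{i'j}$. We set:
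\[ \varphi_j=\frac1r\sum_i\frac{m_{ij}}{a_i},\qquad V_j=\sum_i(m_{ij}-a_i\varphi_j)^2,\qquad V=\sum_jV_j .\]
Let $P_j=\{i\mid m_{ij}>0\}$. We call $j$ {\em heavy} if $|P_j|\ge r/4$, and {\em light} otherwise. Let $b$ be the sum of the $b_z$ over the heavy nodes.

\smallskip
{\em Step 1. The discriminant.} Put $\Theta=\sum_{i,i'}|C_i\circ C_{i'}|$ and $\varphi=\varphi_\cA$. For each $i$ we have:
\[ 0\le\sum_j(m_{ij}-a_i\varphi_j)^2=-C_i\circ C_i+2a_i\,C_i\circ\varphi-a_i^2\,\varphi\circ\varphi .\]
The moduli of the last two terms, summed over $i$, are at most $3r^{-3/5}\Theta$. By \eqref{eq:nc} it follows that $\Theta\lesssim V+\Lambda$. Proposition \ref{p:self} then gives:
\begin{equation}\label{eq:V}
\frac56V\le\sum_{z\in\cN\ \mathrm{free}}b_z+O(\Lambda).
\end{equation}

Let $z\in\cN$. If $q\ge2$, then some $C_i$ has a branch at $z$ which is not an axis. If $q=1$, then $\sum C_i+I$ has at least two principal branches at $z$. In both cases $\sum_im_{iz}^2\ge b_z$, and $\sum_im_{iz}^2\ge2b_z$ if $z$ is free. The Cauchy--Schwarz inequality gives:
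\[ V_z\ge(1-\tau)\sum_im_{iz}^2,\qquad\text{where }\ \tau=\sum_{i\in P_z}a_i^2\Big/\sum_{i\in\cA}a_i^2 .\]
Suppose that $z$ is light and $\tau>1/4$. Then $|P_z|\ge r^{3/5}/4$ and $1-\tau\ge\frac34r^{-2/5}$. Since $\sum_im_{iz}^2\ge(|P_z|-1)b_z$, we get $V_z\ge2b_z$. So, whatever the value of $\tau$, a light node satisfies $b_z\le\frac43V_z$, and $b_z\le\frac23V_z$ if it is free.

Inserting this in \eqref{eq:V}, we find:
\begin{equation}\label{eq:V2}
V+\Theta+\sum_{z\in\cN}b_z\lesssim\Lambda+b .
\end{equation}
Let $D$ and $L$ be the sums of two disjoint subsets of $\cA$. By \eqref{eq:disc}, \eqref{eq:nc} and Proposition \ref{p:S}(b), we have for all $c$:
\begin{equation}\label{eq:discA}
\Delta(\cE_c)\le O(\Lambda+b)-\sum_{z\in\cN}\gamma_z^2/pq .
\end{equation}

Put $t=r/100$. Given a heavy place, we choose $25t$ curves through it. We take for $L$ the sum of the $t$ of least degree, and for $D$ the sum of the others. Proposition \ref{p:stable} applies with $e=2t$, and gives a space $W$ of dimension $22t$.

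\smallskip
{\em Step 2. There is no heavy node.} Otherwise, take a heavy node $z$ with largest $b_z$, and choose $L$ and $D$ at $z$. There are $O(d^2)$ nodes, so $\Lambda+b\lesssim d^2b_z$. We have $w_z(L)\ge(t-2)pq$. By Lemma \ref{l:gaps}, there is a nonzero $c\in W$ with $\gamma_z\ge tpq/2$. Then \eqref{eq:discA} and Proposition \ref{p:stable}(a) give $t^2pq\lesssim d^2b_z$. Hence $t\lesssim d$, which is false for large $M$. Thus $b=0$.

\smallskip
{\em Step 3. Choice of a centre.} Let $j$ be a light place and $P_j'=\{i\mid m_{ij}>2a_i\varphi_j\}$. We have $r\varphi_j\le\sum_{i\in P_j'}m_{ij}+2\varphi_j|P_j|$. Therefore:
\[ r\varphi_j\le2\sum_{i\in P_j'}m_{ij},\qquad\text{while}\qquad\sum_{i\in P_j'}m_{ij}^2\le4V_j .\]
If $j$ is a centre, then the $m_{ij}$ are integers, and $r\varphi_j\le8V_j$. If $j=z$ is a node, then $m_z(N)\le2\sqrt{b_z}$. So $m_z(N)m_{iz}\le2m_{iz}^2$, except for at most one $i$, for which this product is $\le2$. Hence $r\,m_z(N)\varphi_z\le16V_z+4$.

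Let $\cH$ be the set of heavy centres. We have $N\cdot\varphi=N\circ\varphi+\sum_{z\in\cN}m_z(N)\varphi_z$ and $C_i^2\ge C_i\circ C_i$. By \eqref{eq:nc}, \eqref{eq:V2} and the above estimates, the three numbers \eqref{eq:small} are $\lesssim\Lambda/M$. Proposition \ref{p:point} thus provides a heavy centre $o$ with $\Lambda\lesssim d^2/l_o$. We choose $L$ and $D$ at $o$.

\smallskip
{\em Step 4. Conclusion.} Each of the $t$ curves of $L$ meets the fibre over $o$. A singular point carries at most two of their branches, apart from the branches at nodes of $\cN$ which are not axes. An intersection with the fibre at a regular point lies on a dicritical curve. Since $t-14l_o\ge t/2$, Proposition \ref{p:S}(d) leaves two possibilities.

The first is that $t/4$ of these curves have a branch which is not an axis at some node of $\cN$ over $o$. Choose one such branch on each, and let $u_z$ be the number of chosen branches at $z$. There are at most $l_o$ nodes over $o$. So Lemma \ref{l:gaps} applies with $t_z=u_zpq$, and \eqref{eq:discA} gives:
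\[ \Delta(\cE_c)\le O(\Lambda)-\sum u_z^2\le O(\Lambda)-t^2/16l_o .\]

The second is that $t/4$ of the curves meet dicritical curves over $o$. We then choose pairwise disjoint dicritical curves over $o$, and integers $t_E\le L\cdot E$ with sum $t/8$. Lemmas \ref{l:gaps} and \ref{l:modif} give:
\[ \Delta(\cE')\le O(\Lambda)-t^2/384l_o+t .\]

In both cases Proposition \ref{p:stable}(b) yields $t^2\lesssim d^2+tl_o\lesssim d^2+td$. This is false for large $M$.
\end{proof}

\begin{proposition}\label{p:B}{\bf (large degrees)}\\
There are fewer than $2r$ invariant curves of degree $\ge r^{20}$.
\end{proposition}

\begin{proof}
Suppose that we have $2r$ such curves. Let $\cA_0$ consist of the $r$ of least degree, and $\cB$ of the others.

\smallskip
{\em Step 1. Choice of a curve.} For $\cA\subset\cA_0$, let $F(\cA)$ be the set of free nodes at which some curve of $\cA$ has a principal branch. Choose $\cA_1\subset\cA_0$ which maximises $d|\cA_1|-|F(\cA_1)|$. The maximum is at least $dr-O(d^2)>0$, so $\cA_1\ne\emptyset$. For any $\cA\subset\cA_1$, maximality gives $|F(\cA_1)\setminus F(\cA_1\setminus\cA)|\le d|\cA|$. By Hall's marriage theorem, we may therefore assign each node of $F(\cA_1)$ to a curve of $\cA_1$ having a principal branch there, in such a way that no curve receives more than $d$ nodes.

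Apply Proposition \ref{p:self} to $\cA_1$, taking for $\cN$ the set of all nodes at which some curve of $\cA_1$ has a principal branch. At the other nodes, these curves have $m_z^2\le1$. We find a curve $C\in\cA_1$, with set $X$ of assigned nodes, such that:
\[ Y:=C^2-\sum_zu_z\ge-O(\Lambda),\qquad\text{where }\ u_z:=\begin{cases}m_z(C)^2-b_z&\text{if }z\in X,\\ m_z(C)^2&\text{if }z\notin X.\end{cases}\]
Here $z$ runs over all the nodes of $S$, and $u_z\ge0$.

\smallskip
{\em Step 2. The discriminant.} From now on $\cN$ is the set of all nodes. Take $L=2C$ and $D=\sum_{i\in\cB}C_i$. Proposition \ref{p:stable} applies with $e=2$, so that $\dim W=r-2$. We have $C\circ C=Y-\sum_{z\in X}b_z$, and $N\circ C\ge C\circ C$ by \eqref{eq:nc}. Thus \eqref{eq:disc} gives:
\begin{equation}\label{eq:discB}
\Delta(\cE_c)\le O(\Lambda)-8Y+\sum_{z\notin X}\Bigl(b_z-\frac{\gamma_z^2}{pq}\Bigr)+\sum_{z\in X}\Bigl(9b_z-\frac{\gamma_z^2}{pq}\Bigr).
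\end{equation}
The terms of the first sum are $\le6$, by Lemma \ref{l:length}(c). For $z\in X$ we have $n_z\ge3p$, and we shall always require $\gamma_z\ge3p$. This makes the terms of the second sum $\le0$, and it contributes at most $10d$ to the sum in Lemma \ref{l:gaps}. For all such $c$ we get $\Delta(\cE_c)\le O(\Lambda)-8Y\le O(\Lambda)$. By Proposition \ref{p:stable}(a), we also get $Y\lesssim d^2$.

\smallskip
{\em Step 3. The curve $C$ at the nodes.} Put $t=r/4$ and fix a node $z$. By Lemma \ref{l:gaps}, we may further require that $\gamma_z\ge\min(n_z,tpq)$. By Proposition \ref{p:stable}(a), the term of $z$ in \eqref{eq:discB} is $\ge-O(d^2)$. If $tpq\le n_z$, this term is $\le9-t^2$, which is impossible for large $M$. So $\gamma_z\ge n_z\ge2w_z(C)+p$. The term is then $\le-4u_z$; for $z\in X$ we use here that $w_z(C)\ge p$. Hence $u_z\lesssim d^2$ for every node $z$.

It follows that $-O(\Lambda)\le C^2\lesssim d^4$. By \eqref{eq:gsv} and \eqref{eq:nc}, we get $N\cdot C\lesssim d^4$. We also have $C\cdot I\lesssim d^4$. Indeed, a singular point which is not a node contributes at most $1$. At a node $z$, an exceptional axis $\{x=0\}$ contributes $w_z(C)/p\le\sqrt{u_z+1}$. If $\{y=0\}$ is exceptional, then $z\notin X$, and this axis contributes $w_z(C)/q\le\max(1,u_z)$.

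\smallskip
{\em Step 4. Conclusion.} Let $\cH$ be the set of centres $j$ such that $\sum C\cdot E\ge t$, the sum being taken over the dicritical curves over $j$. For $j\notin\cH$, Proposition \ref{p:S}(c) gives $C\cdot E_j^*\lesssim d^3(d^4+t)$. Since $\deg C\ge r^{20}$, the three numbers \eqref{eq:small} for $\cA=\{C\}$ are $\lesssim1/r$. Proposition \ref{p:point} thus provides $o\in\cH$ with $\Lambda\lesssim d^2/l_o$.

Choose pairwise disjoint dicritical curves over $o$, and integers $t_E\le C\cdot E$ with sum $t/2$. Lemma \ref{l:gaps} allows us to impose these gaps together with those on $X$. Lemma \ref{l:modif} then gives $\Delta(\cE')\le O(\Lambda)-t^2/24l_o+t$. By Proposition \ref{p:stable}(b), we get $t^2\lesssim d^2+td$, which is false for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{p:A}, for each integer $0\le s<100$ there are fewer than $r$ irreducible invariant curves with degree in the interval $[r^{s/5},r^{(s+1)/5}]$. By Proposition \ref{p:B}, there are fewer than $2r$ other ones. The theorem therefore holds with $\kappa=102M$.
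\end{proof}

\section{Applications}\label{s:appl}

We first consider real planar vector fields. It was shown recently, by studying linear relations among cofactors, that at most $n(n+1)/2-1$ irreducible algebraic curves may contain a limit cycle of a polynomial vector field of degree $n$ \cite[Corollary 1.2]{Cof}. Corollary \ref{c:main} gives a linear bound.

\begin{corollary}
For a real planar polynomial vector field of degree $n$, at most $\kappa n$ irreducible algebraic curves contain a limit cycle.
\end{corollary}

\begin{proof}
A common factor of the two components does not vanish on a limit cycle, so we may assume that they are coprime. An irreducible curve which contains a limit cycle is invariant. If there are more than $\kappa n$ such curves, then there is a rational first integral. Taking its real or its imaginary part, we may assume that it is real. It has no indeterminacy point on a limit cycle, since the vector field does not vanish there. It is then constant on the open set filled by the orbits which spiral towards the cycle, a contradiction.
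\end{proof}

Jouanolou \cite{Jo} also proved that a foliation of codimension one on $\bP^n$ with infinitely many invariant hypersurfaces has a rational first integral. By slicing with planes, we get a linear threshold which does not depend on $n$.

\begin{proposition}
A holomorphic foliation of codimension one and of degree $d\ge1$ on $\bP^n$ without rational first integral has at most $\kappa d$ irreducible invariant hypersurfaces.
\end{proposition}

\begin{proof}
Suppose that there are more. For all planes in some nonempty Zariski open set, the restricted foliation has degree $\le d$ and more than $\kappa d$ irreducible invariant curves. By Theorem \ref{th:main}, all its leaves are algebraic.

Take a general point of $\bP^n$, and general affine coordinates $(u,w)\in\bC^{n-1}\times\bC$ centred at it. The leaf through this point is locally a graph $w=h(u)$. For general $u$, the function $t\mapsto h(tu)$ is algebraic. Since $\bC$ is uncountable, there is an integer $m$ such that the power series $t^ih(tu)^j$, $0\le i,j\le m$, are linearly dependent for a Zariski dense set of $u$. Their coefficients are polynomials in $u$, so they are linearly dependent over $\bC(u)$. Giving $t$ a general small value, we see that $h$ is algebraic.

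Thus an invariant hypersurface passes through every general point. Jouanolou's theorem then yields a rational first integral, contrary to the hypothesis.
\end{proof}

\end{document}
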